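# A Ratner–Shah theorem for Hilbert geometries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Ratner–Shah theorem to Hilbert geometries. More precisely, in a strictly convex projective manifold of finite volume and dimension $n\ge 3$, every totally geodesic hyperplane is closed or dense. We deduce that a closed strictly convex projective manifold with infinitely many totally geodesic hypersurfaces of bending type is an arithmetic hyperbolic manifold.

## Introduction

The quotients $M=\Omega/\Gamma$ of strictly convex Hilbert geometries form a much larger class than the hyperbolic manifolds. It contains the deformations of Johnson and Millson [JM], their finite volume versions due to Marquis [Mq], and Kapovich's structures on Gromov–Thurston manifolds [Ka]. Benoist [Be1] showed that the compact quotients share the dynamical features of negative curvature. The Margulis lemma of Crampon and Marquis [CM1] and of Cooper, Long and Tillmann [CLT] then led to a description of the quotients of finite volume [CLT, CM2].

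These works carry over the part of hyperbolic geometry that rests on curvature. The rigidity theorems that rest on unipotent flows are a different matter, because the frame bundle of $M$ is no longer a homogeneous space. The best known is due to Ratner [Ra] and Shah [Sh]: in a hyperbolic manifold of finite volume and dimension at least $3$, a totally geodesic hyperplane is closed or dense. Every projective hyperplane is totally geodesic for the Hilbert metric, so the statement makes sense in $M$. We prove that it remains true.

**Theorem 1.** *Let $\Omega\subset\mathbb P^n$, $n\ge3$, be a strictly convex open set, and let $M=\Omega/\Gamma$ be a manifold of finite volume. For every hyperplane $H$ that meets $\Omega$, the image of $H\cap\Omega$ in $M$ is either a closed, properly immersed hypersurface or a dense subset. The union of infinitely many distinct such images is always dense.*

Theorem 1 comes from a statement about the space $\mathcal H$ of hyperplanes that meet $\Omega$. Let $\xi\in\partial\Omega$, let $T_\xi$ be the tangent hyperplane at $\xi$, and let $E$ be a subspace of codimension $2$ in $\mathbb P^n$ with $\xi\in E\subset T_\xi$. The hyperplanes other than $T_\xi$ that contain $E$ form a *pencil*. Every pencil is contained in $\mathcal H$ and covers $\Omega$.

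**Theorem 2.** *Under the hypotheses of Theorem 1, a closed $\Gamma$-invariant subset of $\mathcal H$ either contains a pencil, or is discrete and consists of finitely many orbits.*

To my knowledge, these statements were known only when $\Omega$ is an ellipsoid. The closest work is that of Dey, Douba and Tsouvalas [DDT]. They consider cocompact groups that meet the stabilizer of some ellipsoid in a Zariski dense subgroup, a class containing all known examples in high enough dimension. For these groups they find a dense orbit outside $\Omega$, and they prove minimality on the space of full flags tangent to $\Omega$. With Theorem 2, the latter property determines all orbit closures.

**Corollary 3.** *Suppose moreover that $M$ is compact and that $\Gamma$ acts minimally on the space of full flags tangent to $\Omega$. Then every $\Gamma$-orbit in $\mathcal H$, and every $\Gamma$-orbit in $\mathbb P^n\smallsetminus\overline\Omega$, is closed and discrete or is dense.*

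Our second application concerns compact hypersurfaces $(H\cap\Omega)/\Gamma_H$, where $\Gamma_H$ is the stabilizer of $H$. Such a hypersurface is *of bending type* if $\Gamma_H$ fixes a point outside $H$. This is the condition used in the bending construction, and it always holds in a hyperbolic manifold.

**Theorem 4.** *A closed strictly convex projective manifold of dimension $n\ge3$ with infinitely many compact totally geodesic hypersurfaces of bending type is an arithmetic hyperbolic manifold.*

For hyperbolic manifolds, arithmeticity is due to Bader, Fisher, Miller and Stover [BFMS] and, in dimension $3$, to Margulis and Mohammadi [MM]. The new point is that $\Omega$ must be an ellipsoid. Filip, Fisher and Lowe [FFL] proved the analogous statement for negatively curved real analytic Riemannian metrics. I do not know whether the bending hypothesis in Theorem 4, or the minimality hypothesis in Corollary 3, can be removed.

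The proof of Theorem 2 follows the scheme of minimal sets and drift introduced by Margulis for the Oppenheim conjecture [Ma], and applied to geodesic planes by McMullen, Mohammadi and Oh [MMO]. The difficulty is to find a substitute for the groups on which that scheme relies. We use a space of fractional linear functions on $\Omega$, on which the affine group of the line acts and commutes with $\Gamma$. Unipotent orbits are replaced by level sets of a transverse width, which in general are not horospheres of the Hilbert metric. Convexity replaces polynomial divergence.

## 1. Hilbert geometry

Throughout, $n\ge3$ and $\Omega\subset\mathbb P^n$ is a properly convex and strictly convex open set. The group $\Gamma$ is discrete and torsion free, preserves $\Omega$, and has a quotient $M$ of finite Hilbert volume. Then $\partial\Omega$ is of class $C^1$ [Be1, CLT]. We represent the points of $\overline\Omega$ by vectors in a closed convex cone preserved by $\Gamma$, so that linear forms have signs on $\overline\Omega$.

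We write $d$ for the Hilbert distance and $B(y)$ for the closed ball of radius $1$ about $y$. By strict convexity,

$$y_k\to\xi\in\partial\Omega\ \text{ and }\ \sup_k d(y_k,y_k')<\infty\quad\Longrightarrow\quad y'_k\to\xi. \tag{1}$$

For $H\in\mathcal H$ we put $\partial H=H\cap\partial\Omega$. The sets $H\cap\overline\Omega$ and $\partial H$ depend continuously on $H$. The hyperplanes that meet a given compact subset of $\Omega$ form a compact subset of $\mathcal H$.

Let $\xi\in\partial\Omega$. A *tangent form* at $\xi$ is a linear form $\alpha$ with kernel $T_\xi$ that is positive on $\Omega$. The *chart at $\xi$* is the affine space $\{\alpha=1\}$. We give it coordinates $(x,z)\in\mathbb R^{n-1}\times\mathbb R$ in which $\xi$ is the upward vertical direction. Then

$$\Omega=\{z>F(x)\}.$$

The function $F$ is defined on all of $\mathbb R^{n-1}$, since $\xi$ is a $C^1$ point. It is $C^1$ and strictly convex. It is superlinear, since $T_\xi\cap\overline\Omega=\{\xi\}$. In this chart, a pencil is a full family of parallel vertical hyperplanes. If $H\in\mathcal H$ contains $\xi$, the coordinate $x$ identifies $\partial H\smallsetminus\{\xi\}$ with an affine space of dimension $n-2\ge1$.

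The Margulis lemma enters through the following description of $M$.

**Theorem 1.1** ([CLT], [CM2]; [Be1] when $M$ is compact).

1. *Every $\gamma\neq1$ in $\Gamma$ is hyperbolic or parabolic. In the first case its positive and negative powers push $\Omega$ towards two distinct points of $\partial\Omega$. In the second case it fixes a unique point of $\partial\Omega$, called a cusp point. There are finitely many orbits of cusp points, and none if $M$ is compact.*
2. *In suitable coordinates on the chart at a cusp point, $\Gamma$ contains the maps*
$$(x,z)\mapsto\big(x+a,\ z+\langle a,x\rangle+\tfrac12|a|^2\big),\qquad a\in L,$$
*where $L$ is a lattice of $\mathbb R^{n-1}$.*
3. *The image in $M$ of the horoball $\{z>F(x)+h\}$ at a cusp point leaves every compact set as $h\to\infty$. Choose such a horoball, with $h$ large, for one point in each orbit of cusp points. Their translates are pairwise disjoint, and the complement of their union is $\Gamma K$ for a compact set $K\subset\Omega$.*

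By (2), the function $F(x)-\frac12|x|^2$ is $L$-periodic, hence bounded. The closure of a horoball meets $\partial\Omega$ only at its cusp point, which we call its centre. When $M$ is compact, the family of horoballs is empty and $\Gamma K=\Omega$.

## 2. Abscissas

**Definition 2.1.** An *abscissa* based at $\xi\in\partial\Omega$ is a function $s=\ell/\alpha$ on $\Omega$, where $\alpha$ is a tangent form at $\xi$, and $\ell$ is a linear form that vanishes at $\xi$ and is not a multiple of $\alpha$.

In the chart at $\xi$, an abscissa is a nonconstant affine function of $x$. Its level hyperplanes $\{s=t\}$, $t\in\mathbb R$, form a pencil. We write $\xi(s)=\xi$ and $H(s)=\{s=0\}\in\mathcal H$.

The function $s$ determines the pair $(\ell,\alpha)$ up to a positive factor. This gives a topology on the set $\mathcal N$ of all abscissas, and convergence in $\mathcal N$ implies locally uniform convergence on $\Omega$. The group $\Gamma$ acts on $\mathcal N$ by $\gamma s=s\circ\gamma^{-1}$. The affine group

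$$G=\{\,s\mapsto\lambda s+t\ :\ \lambda>0,\ t\in\mathbb R\,\}$$

also acts on $\mathcal N$, and the two actions commute.

For $y\in\Omega$, we define the *width* of $s$ at $y$, in the chart at $\xi(s)$, by

$$w(s,y)=\max\{\,s(y+v)-s(y)\ :\ y+v\in\overline\Omega,\ y-v\in\overline\Omega\,\}.$$

The vectors $v$ in this formula form a compact convex neighbourhood of $0$, a Macbeath region, which varies continuously with $y$ and $\xi(s)$. Thus $w$ is positive and continuous. Moreover $w(\gamma s,\gamma y)=w(s,y)$ and $w(\lambda s+t,y)=\lambda\,w(s,y)$.

**Lemma 2.2.** *Let $\eta\in\partial\Omega$ be different from $\xi=\xi(s)$. As $y$ runs along the segment from $\eta$ to $\xi$, the width $w(s,y)$ increases strictly from $0$ to $\infty$.*

*Proof.* The segment is a vertical half-line. If $y\pm v\in\overline\Omega$ and $y'$ lies strictly above $y$, then $y'\pm v\in\Omega$, so $v$ can be dilated. This proves strict monotonicity. Any given vector $v$ is admissible once $y$ is high enough, so $w\to\infty$. As $y\to\eta$, the admissible vectors stay bounded, and any limit $v$ of them satisfies $\eta\pm v\in\overline\Omega$. Strict convexity gives $v=0$, so $w\to0$. ∎

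For $\eta\in\partial H(s)\smallsetminus\{\xi(s)\}$, let $u(s,\eta)$ be the unique point of the segment $(\eta,\xi(s))$ where the width of $s$ equals $1$. By Lemma 2.2 it depends continuously on $(s,\eta)$. We set

$$U(s)=\{\,y\in H(s)\cap\Omega\ :\ w(s,y)=1\,\}.$$

The map $u(s,\cdot)$ identifies $\mathbb R^{n-2}$ with $U(s)$. A sequence in $U(s)$ that leaves every compact subset of $\Omega$ converges to $\xi(s)$.

**Lemma 2.3.** *Let $K\subset\Omega$ be compact.*

1. *The set of pairs $(s,y)$ with $y\in K\cap U(s)$ is compact.*
2. *Let $y_k\in K$ and $s_k\in\mathcal N$. Suppose that on $B(y_k)$ the functions $s_k$ are uniformly bounded and have oscillation bounded away from $0$. Then $(s_k)$ has a subsequence that converges in $\mathcal N$.*

*Proof.* Write $s_k=\ell_k/\alpha_k$, with $\alpha_k$ equal to $1$ at a fixed base vector. These tangent forms lie in a compact set. In both cases the hypothesis bounds $\ell_k$, so we may assume that $(\ell_k,\alpha_k)\to(\ell,\alpha)$. The form $\ell$ vanishes at the point of tangency of $\alpha$. It is not a multiple of $\alpha$, since otherwise the widths, or the oscillations, would tend to $0$. ∎

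## 3. Proof of Theorems 1 and 2

In §3.1 and §3.2, $Z$ is a closed $\Gamma$-invariant subset of $\mathcal H$ that **is not discrete and contains no pencil**. We shall reach a contradiction in §3.3.

### 3.1. Three technical lemmas

**Lemma 3.1.** *There is no abscissa $s$ such that $\{s=t\}\in Z$ for all $t$ in a nonempty open interval.*

*Proof.* Suppose there is one. We may assume that the interval contains $0$. There are only countably many cusp points, so we can choose $\eta\in\partial H(s)\smallsetminus\{\xi(s)\}$ that is not one of them. The end at $\eta$ of the segment $(\eta,\xi(s))$ is not contained in a horoball. Hence this segment contains points $y_k\to\eta$ with $\gamma_ky_k\in K$ for some $\gamma_k\in\Gamma$.

Put $\lambda_k=1/w(s,y_k)$. Then $\lambda_k\to\infty$ and $y_k\in U(\lambda_ks)$. By Lemma 2.3 we may assume that $\gamma_k(\lambda_ks)\to s'$. For every $t\in\mathbb R$, the hyperplane $\{s'=t\}$ is the limit of $\gamma_k\{s=t/\lambda_k\}$, which lies in $Z$ for large $k$. So $Z$ contains a pencil, a contradiction. ∎

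**Lemma 3.2.** *Let $\xi$ be a cusp point.*

1. *In the chart at $\xi$, the vertical hyperplanes of $Z$ have only finitely many directions.*
2. *For $h$ large, every hyperplane of $Z$ that meets $\{z>F(x)+h\}$ contains $\xi$.*

*Proof.* We use the coordinates of Theorem 1.1(2).

(1) Let $\nu$ be a unit vector. If $\{\langle\nu,x\rangle=t\}$ lies in $Z$, so does $\{\langle\nu,x\rangle=t+t'\}$ for every $t'$ in the subgroup $\langle\nu,L\rangle$ of $\mathbb R$. If this subgroup is $m\mathbb Z$ with $m\ge\delta>0$, then $\nu/m$ is a vector of the dual lattice of norm at most $1/\delta$. For each $\delta$, this happens for only finitely many $\nu$.

Suppose that distinct directions $\nu_k\to\nu$ occur in $Z$. Then the subgroups $\langle\nu_k,L\rangle$ become dense in $\mathbb R$. Since $Z$ is closed, it contains the pencil of direction $\nu$, a contradiction.

(2) A nonvertical hyperplane that meets a high horoball has an equation

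$$z-\tfrac12|x|^2=\tfrac12\big(r^2-|x-q|^2\big),\qquad\text{that is,}\qquad \langle q,x\rangle-z=\tfrac12\big(|q|^2-r^2\big),$$

with $r$ large. The lattice $L$ translates $q$ and preserves $r$.

Suppose that $Z$ contains such hyperplanes with $r_k\to\infty$, and let $\nu$ be any unit vector. After translating by $L$, we may assume that $q_k-r_k\nu$ is bounded. Divide the second equation by $|q_k|$. A subsequence of these hyperplanes then converges to a hyperplane $\{\langle\nu,x\rangle=t\}$. So every direction occurs in $Z$, which contradicts (1). ∎

We now fix the horoballs of Theorem 1.1(3) so high that a hyperplane of $Z$ meeting one of them contains its centre. We fix $K$ accordingly. Let $Z_0$ be the set of hyperplanes that are not isolated in $Z$ and meet none of these horoballs. It is closed and $\Gamma$-invariant, and $H\cap\Omega\subset\Gamma K$ for every $H\in Z_0$.

**Lemma 3.3.** *The set $Z_0$ is not empty.*

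*Proof.* Let $H$ be a nonisolated point of $Z$. Suppose that $H$ meets two horoballs, with centres $\xi_1\ne\xi_2$. Every $H'\in Z$ close to $H$ also meets both, and so contains $\xi_1$ and $\xi_2$. By Lemma 3.2(1), $H'$ is parallel to $H$ in the chart at $\xi_1$. Both contain $\xi_2$, so $H'=H$. This contradicts the choice of $H$.

So $H$ meets at most one horoball. If it meets none, we are done. Otherwise call that horoball $O$, and choose points $y_k\in H\cap\Omega$ converging to a point of $\partial H$ other than the centre of $O$. By (1), $d(y_k,O)\to\infty$. For large $k$ there is $\gamma_k\in\Gamma$ with $\gamma_ky_k\in K$, and we may assume that $\gamma_kH\to H_0$.

The hyperplane $H_0$ is not isolated in $Z$. If it met a horoball $O'$, then $H$ would meet $\gamma_k^{-1}O'$ within bounded distance of $y_k$, which is impossible. Hence $H_0\in Z_0$. ∎

### 3.2. Key lemmas of Hilbert geometry

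Let $\mathcal N_0=\{s\in\mathcal N: H(s)\in Z_0\}$. This set is closed and $\Gamma$-invariant. For $s\in\mathcal N_0$ we have $U(s)\subset\Gamma K$. By Lemma 2.3(1), every $\Gamma$-orbit in $\mathcal N_0$ meets the compact set

$$\mathcal K=\{s\in\mathcal N_0: U(s)\cap K\ne\varnothing\}.$$

The same lemma gives a constant $c>0$ such that

$$\max_{B(y)}|s|\ge c\qquad\text{for all } s\in\mathcal N_0,\ y\in U(s).$$

We measure the gap between two abscissas near a point $y$ by

$$\Delta(s,s',y)=\max_{B(y)}|s'-s|.$$

This function is continuous and $\Gamma$-invariant. Fix $0<\varepsilon\le c/4$. If $s\in\mathcal N_0$, $y\in U(s)$ and $\Delta(s,s',y)\le\varepsilon$, then

$$\text{the oscillation of } s' \text{ on } B(y) \text{ is at least } c/2. \tag{2}$$

**Lemma 3.4.** *Let $s\in\mathcal N_0$ and $s'\in\mathcal N$. Suppose that $\Delta(s,s',u(s,\eta))\le\varepsilon$ for all $\eta$ in an open half-space $P$ of $\partial H(s)\smallsetminus\{\xi(s)\}$. Then $s'=\lambda s+t$, with $|t|\le\varepsilon$ and $|\lambda-1|\le2\varepsilon/c$.*

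*Proof.* Put $\xi=\xi(s)$, and let $\eta_j$ tend to infinity in $P$. The points $y_j=u(s,\eta_j)$ converge to $\xi$, and by (1) the balls $B(y_j)$ shrink to $\xi$. If $\xi(s')\ne\xi$, then $s'$ extends continuously to $\xi$, so its oscillation on $B(y_j)$ tends to $0$. This contradicts (2).

Hence $s'$ is based at $\xi$, and it is an affine function of $x$. It is bounded by $\varepsilon$ on $P$, so it is constant on $H(s)$. Therefore $s'=\lambda s+t$ with $|t|\le\varepsilon$. Evaluating at a point of $B(y_1)$ where $|s|\ge c$ gives the bound on $\lambda$. ∎

The next lemma plays the role of polynomial divergence.

**Lemma 3.5.** *Let $s\in\mathcal N_0$, and let $s_k\to s$ in $\mathcal N$ with $s_k\notin Gs$. After passing to a subsequence, there are $\gamma_k\in\Gamma$ and $s_\infty\in\mathcal N_0$ such that*

$$\gamma_ks\to s_\infty,\qquad \gamma_ks_k\to\lambda s_\infty+t,$$

*where $(\lambda,t)\ne(1,0)$, $|t|\le\varepsilon$ and $|\lambda-1|\le2\varepsilon/c$.*

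*Proof.* Write $s=\ell/\alpha$, $\xi=\xi(s)$ and $H=H(s)$. On $\partial H\smallsetminus\{\xi\}$, consider the continuous functions

$$\Delta_k(\eta)=\Delta(s,s_k,u(s,\eta)).$$

They tend to $0$ locally uniformly. By Lemma 3.4, each of them exceeds $\varepsilon$ somewhere.

*Choice of $\gamma_k$.* Fix $\eta_0\in\partial H\smallsetminus\{\xi\}$ and a tangent form $\beta$ at $\eta_0$. On the affine space $\partial H\smallsetminus\{\xi\}$, the function $\beta/\alpha$ is a positive multiple of $F$ minus its tangent at $\eta_0$. It is therefore convex and proper, with minimum $0$ at $\eta_0$.

Let $R_k$ be the minimum of $\beta/\alpha$ on $\{\Delta_k\ge\varepsilon\}$, attained at a point $\eta_k$. Then $R_k\to\infty$, and for large $k$,

$$\Delta_k(\eta_k)=\varepsilon,\qquad \Delta_k<\varepsilon\ \text{ on }\ \{\beta-R_k\alpha<0\}. \tag{3}$$

Put $y_k=u(s,\eta_k)$ and choose $\gamma_k$ with $\gamma_ky_k\in K$. By Lemma 2.3 and (2), we may assume that

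$$\gamma_ks\to s_\infty,\qquad \gamma_ks_k\to s'_\infty,\qquad \gamma_ky_k\to y_\infty=u(s_\infty,\eta_\infty).$$

Then $\gamma_k\eta_k\to\eta_\infty$. Also $\Delta(s_\infty,s'_\infty,y_\infty)=\varepsilon$, so $s'_\infty\ne s_\infty$. Write $\xi_\infty=\xi(s_\infty)$ and $H_\infty=H(s_\infty)$.

We claim that $\gamma_k\eta_0\to\xi_\infty$. Otherwise, by continuity of $u$, a subsequence of $\gamma_ku(s,\eta_0)$ would converge in $\Omega$. Then $d(u(s,\eta_0),y_k)$ would be bounded along it, contrary to $R_k\to\infty$.

*The region in (3) converges to a half-space.* Fix a Euclidean norm on linear forms. Let $\zeta_k$ be the unit form, orthogonal to $\ell\circ\gamma_k^{-1}$, that agrees on $\gamma_kH$ with a positive multiple of $(\beta-R_k\alpha)\circ\gamma_k^{-1}$. We may assume that $\zeta_k\to\zeta$, and $\zeta$ does not vanish identically on $H_\infty$. By construction,

$$\zeta_k(\gamma_k\eta_k)=0,\qquad \zeta_k(\gamma_k\xi)>0,\qquad \zeta_k(\gamma_k\eta_0)<0 .$$

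Both $\gamma_k\xi$ and $\gamma_k\eta_0$ converge to $\xi_\infty$. Hence $\zeta(\xi_\infty)=0$ and $\zeta(\eta_\infty)=0$.

In the chart at $\xi_\infty$, the restriction of $\zeta$ to $H_\infty$ is thus an affine function of $x$ alone. It has a zero and is not identically zero. So

$$P=\{\eta\in\partial H_\infty\smallsetminus\{\xi_\infty\}:\zeta(\eta)<0\}$$

is an open half-space.

Every $\eta\in P$ is a limit of points of $\gamma_k\partial H$, and $\zeta_k$ is negative at these points for large $k$. By (3) and continuity, $\Delta(s_\infty,s'_\infty,u(s_\infty,\eta))\le\varepsilon$. Lemma 3.4, applied to $s_\infty$ and $s'_\infty$, completes the proof. ∎

The element of $G$ produced by Lemma 3.5 may be a pure dilation, which does not move the hyperplane. The last lemma deals with that case.

**Lemma 3.6.** *Let $Y\subset\mathcal N_0$ be nonempty, closed, and invariant under $\Gamma$ and under multiplication by positive scalars. Then there are $s'\in Y$ and $t\ne0$ with $\{s'=t\}\in Z$.*

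*Proof.* Take $s=\ell/\alpha\in Y$, and put $H=H(s)$ and $\xi=\xi(s)$. Since $H$ is not isolated in $Z$, there are hyperplanes $H_k=\ker\ell_k\ne H$ in $Z$ that converge to $H$. After rescaling and passing to a subsequence, the restrictions of the $\ell_k$ to $H$ converge to a nonzero linear form $\ell_\infty$ on $H$. Choose $\eta\in\partial H\smallsetminus\{\xi\}$ with $\ell_\infty(\eta)\ne0$.

Consider the function $y\mapsto d(y,H_k\cap\Omega)$ on the segment $(\eta,\xi)$. It tends to $0$ locally uniformly as $k\to\infty$. For fixed large $k$ we have $\eta\notin H_k$, so by (1) it tends to $\infty$ as $y\to\eta$. Hence the segment contains points $y_k\to\eta$ with $d(y_k,H_k\cap\Omega)=1$.

Put $s_k=s/w(s,y_k)$. Then $s_k\in Y$ and $y_k\in U(s_k)$. Choose $\gamma_k$ with $\gamma_ky_k\in K$. We may assume that

$$\gamma_ks_k\to s'=\ell'/\alpha'\in Y,\qquad \gamma_ky_k\to y',\qquad \gamma_kH_k\to\ker\ell''\in Z .$$

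The hyperplane $\ker\ell''$ is at distance $1$ from $y'$, so $\ell''(y')\ne0$.

The balls $B(y_k)$ shrink to $\eta$. So on $H\cap B(y_k)$, the functions $\ell_k/\alpha$ converge uniformly to the nonzero constant $\ell_\infty(\eta)/\alpha(\eta)$. It follows that $\ell''/\alpha'$ is a nonzero constant on a neighbourhood of $y'$ in $H(s')$.

Thus $\ell''=a\alpha'+b\ell'$ with $a\ne0$. Since $\ker\ell''$ meets $\Omega$, we also have $b\ne0$. Therefore $\ker\ell''=\{s'=-a/b\}$. ∎

### 3.3. Proof of the theorems

*Proof of Theorem 2.* Let $Z\subset\mathcal H$ be closed and $\Gamma$-invariant. No section $H\cap\Omega$ lies in a single horoball, so every section meets $\Gamma K$. If $Z$ is discrete, only finitely many of its elements meet $K$, and $Z$ consists of finitely many orbits.

Suppose now that $Z$ is not discrete and contains no pencil, so that §3.1 and §3.2 apply. By Lemma 3.3, $\mathcal N_0$ is not empty. Each of its nonempty closed invariant subsets meets the compact set $\mathcal K$. Zorn's lemma therefore provides a minimal nonempty closed $\Gamma$-invariant set $Y\subset\mathcal N_0$. Let

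$$G_Y=\{g\in G: gY=Y\}.$$

This is a closed subgroup of $G$. Since $G$ commutes with $\Gamma$, each $gY$ is also minimal. Hence $g\in G_Y$ as soon as $gY$ meets $Y$.

*Step 1: $Y$ is not discrete.* Suppose that it is. Then $Y\cap\mathcal K$ is finite, so the stabilizer of any $s\in Y$ acts cocompactly on $U(s)$. As $n\ge3$, the set $U(s)$ is not compact, and this stabilizer contains some $\gamma\neq1$.

For $y\in U(s)$, the points $\gamma^ky$ stay in $U(s)$, so they converge to $\xi(s)$ both as $k\to+\infty$ and as $k\to-\infty$. Thus $\gamma$ is parabolic and $\xi(s)$ is a cusp point. Then $H(s)$ meets the horoball centred at $\xi(s)$, contrary to $H(s)\in Z_0$.

*Step 2: $G_Y$ is not discrete.* By Step 1 there is a sequence $s_k\to s$ in $Y$ with $s_k\ne s$. If $s_k=g_ks$ with $g_k\in G$ for infinitely many $k$, then these $g_k$ are nontrivial elements of $G_Y$ that tend to the identity. Otherwise, Lemma 3.5 gives a nontrivial element of $G_Y$ with $|t|\le\varepsilon$ and $|\lambda-1|\le2\varepsilon/c$, for every small $\varepsilon$.

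*Step 3: conclusion.* By Step 2, $G_Y$ contains a one-parameter subgroup of the affine group of $\mathbb R$. This subgroup consists either of all translations, or of all positive dilations with some centre $t_0$.

Suppose first that it does not fix $0$. Take $s\in Y$. For $g$ in the subgroup, the hyperplane $H(gs)=\{s=g^{-1}(0)\}$ lies in $Z$, and the numbers $g^{-1}(0)$ fill an open interval. This contradicts Lemma 3.1.

Otherwise, $Y$ is invariant under multiplication by positive scalars. By Lemma 3.6, there is $t\ne0$ for which the set

$$\{s\in Y:\{s=t\}\in Z\}$$

is not empty. It is closed and $\Gamma$-invariant, so it equals $Y$. Take $s\in Y$ and apply this to $\lambda s$. We find that $\{s=t/\lambda\}\in Z$ for all $\lambda>0$, which again contradicts Lemma 3.1. ∎

*Proof of Theorem 1.* Let $Z$ be the closure of $\Gamma H$ in $\mathcal H$. If $Z$ is discrete, every compact subset of $\Omega$ meets only finitely many translates of $H$. The map $(H\cap\Omega)/\Gamma_H\to M$ is then a proper immersion.

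Otherwise $Z$ contains a pencil. Every point of $\Omega$ lies on a member of this pencil, and so is a limit of points of $\Gamma H\cap\Omega$.

Finally, by Theorem 2, the closure of a union of infinitely many orbits always contains a pencil. This proves the last assertion. ∎

*Proof of Corollary 3.* Let $Z$ be an orbit closure in $\mathcal H$ that is not discrete. The tangent flags whose subspace of codimension $2$ defines a pencil contained in $Z$ form a closed invariant set. It is not empty, by Theorem 2, so it consists of all tangent flags. Every element of $\mathcal H$ belongs to some pencil, so $Z=\mathcal H$.

The points outside $\overline\Omega$ are the hyperplanes that meet the dual convex set $\Omega^*$. This set is strictly convex, $\Gamma$ acts cocompactly on it [Be1], and duality identifies its tangent flags with those of $\Omega$. The first case therefore applies to it. ∎

## 4. Proof of Theorem 4

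In this section $M$ is compact. We use the following known results.

* A torsion-free discrete group acting cocompactly on a strictly convex open set of dimension at least $2$ acts minimally on its boundary. For each nontrivial element $\gamma$, the eigenvalues of largest and smallest modulus are simple. Their eigenlines $\gamma^+,\gamma^-$ lie on the boundary, and $T_{\gamma^\pm}$ is the invariant hyperplane complementary to $\gamma^\mp$ [Be1].
* If $\Omega$ is not an ellipsoid, then $\Gamma\cap\mathrm{SL}_{n+1}(\mathbb R)$ is Zariski dense in $\mathrm{SL}_{n+1}(\mathbb R)$ [Be2]. It then contains an element whose eigenvalues have pairwise distinct moduli [BL].

### 4.1. Mirrors

Call $H\in\mathcal H$ a *mirror* if the tangent hyperplanes $T_\xi$, $\xi\in\partial H$, have a common point, called its *pole*. Mirrors are the planar shadow boundaries of Blaschke's characterization of ellipsoids.

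The supporting hyperplanes of $H\cap\Omega$ inside $H$ have no common point. Hence a pole never lies in $H$. It is also unique, since the line through two poles would meet $H$. By continuity of $\xi\mapsto T_\xi$, the mirrors form a closed $\Gamma$-invariant subset of $\mathcal H$, on which the pole depends continuously.

**Lemma 4.1.** *A hyperplane that defines a compact hypersurface of bending type is a mirror.*

*Proof.* Let $p\notin H$ be fixed by $\Gamma_H$, and let $\gamma\in\Gamma_H$ be nontrivial. The points $\gamma^\pm$ lie in $\partial H$. So $p$ is an eigenline of $\gamma$ different from $\gamma^-$, and $p\in T_{\gamma^+}$. The set of $\xi\in\partial H$ with $p\in T_\xi$ is thus nonempty, closed and $\Gamma_H$-invariant. By minimality it is all of $\partial H$. ∎

**Lemma 4.2.** *If all members of a pencil based at $\xi$ are mirrors, their poles lie on one line through $\xi$.*

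*Proof.* Write the pencil as $\{s=t\}$, $t\in\mathbb R$, in the chart at $\xi$. The pole of $\{s=t\}$ lies in $T_\xi$. It is therefore a direction $(v_t,\varphi_t)$ of the chart, which we normalize by $ds(v_t)=1$. The mirror condition says that $dF_x(v_t)=\varphi_t$ whenever $s(x)=t$.

Let $s(x)=0$. Applying convexity at $x$, and then at $x+tv_0$, we get

$$F(x+tv_0)\ge F(x)+t\varphi_0,\qquad F(x+tv_0-tv_t)\ge F(x+tv_0)-t\varphi_t .$$

Put $v=t(v_0-v_t)$. Then $ds(v)=0$, and $F(x+v)-F(x)$ is bounded below on $\{s=0\}$. Iterating gives $F(x-mv)\le F(x)+O(m)$ as $m\to+\infty$. Since $F$ is superlinear, $v=0$. So all the poles lie on the line through $(v_0,\varphi_0)$ and $\xi$. ∎

### 4.2. Proof of the theorem

**Proposition 4.3.** *If $\Omega$ is not an ellipsoid, there are only finitely many $\Gamma$-orbits of mirrors.*

*Proof.* Otherwise, by Theorem 2, there is a pencil of mirrors $\ker(\ell+t\alpha)$, $t\in\mathbb R$, based at a point $\xi$. By Lemma 4.2 their poles lie in the span of $\xi$ and some vector $p$.

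Take $\gamma\in\Gamma$ with an eigenbasis $e_1,\dots,e_{n+1}$ whose eigenvalues have strictly decreasing moduli. Let $e_1^*,\dots,e_{n+1}^*$ be the dual basis. By Zariski density, we may replace the pencil by a $\Gamma$-translate for which

$$\alpha(e_{n+1})\ne0,\qquad(\ell\wedge\alpha)(e_n,e_{n+1})\ne0,\qquad(e_1^*\wedge e_2^*)(p,\xi)\ne0 .$$

By the first condition, some member $H'=\ker\ell'$ of the pencil contains $e_{n+1}=\gamma^-$. By the second, $\ell'(e_n)\ne0$. The pole $p'$ of $H'$ lies in $T_{\gamma^-}=\ker e_1^*$. By the third condition, $e_2^*(p')\ne0$. Consequently, as $k\to+\infty$,

$$\gamma^kH'\to\ker e_n^*,\qquad \gamma^kp'\to e_2 .$$

The hyperplane $\ker e_n^*$ contains the segment $(\gamma^-,\gamma^+)$, so it belongs to $\mathcal H$. It is therefore a mirror with pole $e_2$. But $n\ge3$, so $e_2\in\ker e_n^*$. This is impossible, since a pole never lies in its mirror. ∎

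*Proof of Theorem 4.* By Lemma 4.1 there are infinitely many orbits of mirrors. By Proposition 4.3, $\Omega$ is an ellipsoid, so $M$ is hyperbolic. A closed hyperbolic manifold of dimension at least $3$ with infinitely many compact totally geodesic hypersurfaces is arithmetic [BFMS]. ∎
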